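\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf{Q}}\newcommand{\Z}{\mathbf{Z}}\newcommand{\C}{\mathbf{C}}
\newcommand{\Qb}{\breve{\mathbf{Q}}_p}\newcommand{\B}{\mathbf{B}}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\st}{\mathrm{st}}\newcommand{\cris}{\mathrm{cris}}
\newcommand{\zz}{\langle z\rangle}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\St}{St}\DeclareMathOperator{\gr}{gr}

\title{De Rham representations as limits of \'etale cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse, modulo all powers of $p$, to the comparison theorems of $p$-adic Hodge theory. A representation of the Galois group of a $p$-adic field is de Rham with Hodge--Tate weights in $[0,h]$ if and only if its torsion quotients occur in the degree $h$ cohomology of smooth projective $h$-dimensional varieties which all become semi-stable over one finite extension. The same holds for potentially crystalline representations and good reduction. We deduce that the de Rham locus of a rigid analytic family is cut out, as a possibly non-reduced subspace, by the linear relations which Galois elements satisfy on \'etale cohomology.
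\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $K/\Q_p$ be finite. Fontaine introduced the crystalline, semi-stable and de Rham conditions to describe the action of $\Gal_K$ on the cohomology of varieties. Once the Hodge--Tate weights are bounded, these conditions are closed. They define analytic subspaces in families, by Berger--Colmez \cite{BC} and Bellovin \cite{Bel}, and they can be tested modulo powers of $p$, by Liu \cite{Liu}.

We ask whether cohomology satisfies any further closed condition of this kind. There is reason to suspect that it does. In a family of Galois representations the Hodge filtration moves freely, whereas in a family of varieties it is subject to Griffiths transversality. We show that, up to a finite extension of $K$, there is no further condition.

Fix $h\geq1$. A \emph{variety} will mean a smooth projective scheme of pure dimension $h$, not necessarily connected. We write $H(X)$ for $H^h_{\text{\'et}}(X_{\overline K},\Z_p)$ modulo torsion.

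\begin{thm}\label{main}
Let $V$ be a finite-dimensional $\Q_p$-representation of $\Gal_K$, and let $T\subset V$ be a stable lattice. The following are equivalent.
\begin{enumerate}
\item $V$ is de Rham (resp.\ potentially crystalline), with Hodge--Tate weights in $[0,h]$.
\item There is a finite extension $K'/K$ such that, for every $n\geq1$, the module $T/p^n$ is a subquotient of $H(X_n)$ for some variety $X_n$ over $K$ having semi-stable (resp.\ good) reduction over $K'$.
\end{enumerate}
\end{thm}

There is no restriction on $p$, on $h$, on the ramification of $K$, or on the multiplicities of the weights. The content of (2) is that neither $K'$ nor the degree depends on $n$.

Let $J_K^{\st}$ (resp.\ $J_K^{\cris}$) be the ideal of elements of $\Z_p[\![\Gal_K]\!]$ which kill $H(X)$ for every variety $X/K$ with semi-stable (resp.\ good) reduction. These ideals are defined without period rings, and they provide equations for the loci of \cite{Bel}.

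\begin{thm}\label{loci}
Let $A$ be a $\Q_p$-affinoid algebra, and let $V$ be a finite projective $A$-module with a continuous linear action of $\Gal_K$. For every sufficiently large finite extension $K'/K$, the matrix coefficients on $V$ of the elements of $J_{K'}^{\st}$ generate the kernel of $A\to A_{\dR}^{[0,h]}$. Likewise, those of $J_{K'}^{\cris}$ generate the ideal of the locus where $V|_{\Gal_{K'}}$ is crystalline with Hodge--Tate weights in $[0,h]$.
\end{thm}

The implication (2)$\Rightarrow$(1) of Theorem~\ref{main} is known. It follows from the comparison theorems \cite{Ts} and from Fontaine's conjecture on limits, proved by Liu \cite{Liu} after work of Breuil and Berger. For $h=1$ and $V$ crystalline, the converse is essentially known too: $T^\vee$ comes from a $p$-divisible group \cite{Ki1}, and by Raynaud's theorem its torsion embeds in abelian schemes \cite[Th\'eor\`eme 3.1.1]{BBM}. Theorem~\ref{main} is an analogue of this in all weights. It should be distinguished from the results of Emerton--Gee \cite{EG}, which pass from mod $p$ cohomology to crystalline lattices, and from the density of crystalline points of unbounded weights in deformation spaces \cite{BIP}.

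\begin{remark}
We do not claim that $V$ itself occurs in cohomology; its Frobenius eigenvalues need not be Weil numbers. We also do not prove that one can take $K'=K$ when $V$ is already crystalline or semi-stable.
\end{remark}

The proof has two parts. We first show that, after adding a summand and extending $K$, any semi-stable representation can be joined to an explicit \emph{standard} one by a chain of families over discs. We then show that a relation which holds on the cohomology of hypersurfaces holds on \emph{every} small deformation of the filtration of a standard representation, transversal or not. The relation propagates along the chain.

The second part is modelled on Osgood's example \cite{Os}: the two-dimensional image of $(x,y)\mapsto(x,xy,xye^y)$ lies in no analytic hypersurface at the origin. A relation gives a power series with one set of variables for each embedding of $K$. Near a point with enough symmetry, this series is polynomial in each set of variables, to every order in the others. Transversality imposes analytic equations on a period map, but when the monodromy is large it imposes no algebraic ones.

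Several ideas are borrowed. The passage from complex monodromy to $p$-adic period maps is as in Lawrence--Venkatesh \cite{LV}. Our pairs are the modifications of bundles of Fargues--Fontaine \cite{FF}. Contracting a Hodge--Tate period by diagonal matrices is a device from \cite{Sch}, and the rotation in Section~\ref{connect} is that of Whitehead's lemma. The hypergeometric structure of the pencil in Section~\ref{geometry} is classical; see \cite{Ka}.

\subsection{Structure of this paper}

Section~\ref{prelim} restates the problem in terms of annihilators and introduces standard modules. Section~\ref{connect} constructs the chain of families. Section~\ref{geometry} finds the standard modules in a Fermat hypersurface and in the limit of a Dwork pencil. Section~\ref{density} carries out the power series argument, and Section~\ref{proofs} proves Theorems~\ref{main} and~\ref{loci}.

\subsection*{Notation and conventions}

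The cyclotomic character has Hodge--Tate weight $-1$. We write $\Qb$ for the completed maximal unramified extension of $\Q_p$, and $\breve K=K\Qb$, so that $\Gal_{\breve K}$ is the inertia group of $K$. The letter $L$ denotes a finite extension of $\Qb$ in $\C_p$; an object is \emph{algebraic} if it is defined over some $L$. We put $B=\B_{\dR}^+$ and $\B_e=\B_{\cris}^{\varphi=1}$, and a subscript $B$ denotes extension of scalars. We embed $\B_{\st}$ in $\B_{\dR}$ using $\log p=0$. For a Banach space $U$ we put $U\zz=U\widehat\otimes\Q_p\zz$. The symbol $*$ is $\st$ or $\cris$, and a variety has \emph{type} $*$ if it has semi-stable or good reduction, accordingly.

\section{Preliminaries}\label{prelim}

\subsection{Annihilators}

We use Liu's theorem \cite{Liu} in the following form. If every $T/p^n$ is a quotient of a lattice in a semi-stable (resp.\ crystalline) representation of $\Gal_K$ with weights in $[0,h]$, then $T[1/p]$ is semi-stable (resp.\ crystalline) with weights in $[0,h]$.

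\begin{lemma}\label{ann}
Let $T$ and $H_i$ be continuous representations of a profinite group $\Gamma$ on finite free $\Z_p$-modules. The common annihilator of the $H_i$ in $\Z_p[\![\Gamma]\!]$ kills $T$ if and only if every $T/p^n$ is a subquotient of a finite direct sum of the $H_i$.
\end{lemma}
\begin{proof}
Suppose it kills $T$. By compactness, the open ideal annihilating $T/p^n$ contains the annihilator $\mathfrak b$ of a finite sum $H$ of the $H_i$. Then $T/p^n$ is a quotient of a power of $\Z_p[\![\Gamma]\!]/\mathfrak b$. This left module embeds in $\End(H)$, which is a power of $H$. The converse is clear.
\end{proof}

Let $I_K^*\subset\Z_p[\![\Gal_{\breve K}]\!]$ be the common annihilator of the $H(X)$, for $X$ of type $*$ over a finite unramified extension of $K$.

\begin{lemma}\label{inertia}
Let $T$ be a lattice in a representation of $\Gal_K$. If $I_K^*$ kills $T$, then so does $J_K^*$.
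\end{lemma}
\begin{proof}
By Lemma~\ref{ann}, $T/p^n$ is a $\Gal_{\breve K}$-subquotient of some $H(X)/p^m$, with $X$ of type $*$ over an unramified extension $K''$. Enlarge $K''$ until $\Gal_{K''}$ and $\Gal_{\breve K}$ have the same image on $T/p^n\oplus H(X)/p^m$. Then $T/p^n$ is a $\Gal_{K''}$-subquotient. It embeds in its induction to $\Gal_K$. The induction of $H(X)$ is the cohomology of $X$ viewed over $K$, which still has type $*$.
\end{proof}

\subsection{Pairs and filtered modules}

A \emph{pair} $(W,\Xi)$ consists of a finite-dimensional $\Q_p$-space $W$ and a $B$-lattice $W_B\subset\Xi\subset t^{-h}W_B$. Put $U=(\B_e\otimes W)\cap\Xi$. The fundamental exact sequence $0\to\Q_p\to\B_e\to\B_{\dR}/B\to0$ gives an exact sequence of Banach spaces
\begin{equation}\label{fund}
0\to W\to U\to\Xi/W_B\to0 .
\end{equation}
The topology of $U$ is induced by that of $\Xi$, and also by that of $\Xi/t^{h+1}\Xi$. Subspaces and quotients of $W$ inherit pair structures, and by \eqref{fund} the formation of $U$ is exact on the resulting sequences. A \emph{form} of $(W,\Xi)$ is a pair $(W',\Xi)$ with $\B_e\otimes W'=\B_e\otimes W$ inside $\Xi[1/t]$. All forms have the same space $U$.

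Let $D$ be a $(\varphi,N)$-module over $\Qb$. Filtrations $F$ on $D_L$ will always have jumps in $[0,h]$. Put
\begin{gather*}
\Xi_D=t^{-h}D_B,\qquad U_D=(\B_{\st}\otimes D)^{\varphi=1,N=0}\cap\Xi_D,\\
\Lambda_F=\textstyle\sum_i t^{-i}B\otimes_LF^i,\qquad V(D,F)=U_D\cap\Lambda_F.
\end{gather*}
If $F$ is admissible, then $V=V(D,F)$ is the associated representation of $\Gal_L$, we have $V_B=\Lambda_F$, and $(V,\Xi_D)$ is a pair with $U=U_D$.

We say that $\lambda\in\Z_p[\![\Gal_L]\!]$ \emph{kills a neighborhood of} $(D,F)$ if it kills $V(D,kF)$ for all $k\in\GL(D_L)$ close to $1$. This property passes to direct summands.

\subsection{Standard modules}

Let $w=(w_i)$ be a periodic sequence of integers with least period $f$. Let $P(w)$ have basis $(e_i)_{i\in\Z/f}$ over $\Qb$, with $\varphi e_i=p^{w_i}e_{i+1}$, $N=0$, and $e_i$ of filtration degree $w_i$. It is isoclinic, with slope the mean of $w$. It is admissible, since it corresponds to a product of powers of Lubin--Tate characters. Let $\St_\rho$ have basis $e_0,\dots,e_{\rho-1}$, with $\varphi e_j=p^je_j$, $Ne_j=e_{j-1}$, $Ne_0=0$, and $e_j$ of degree $j$.

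Call $w$ \emph{gentle} if $|w_{i+1}-w_i|\leq1$ for all $i$ and $w_{i+1}=w_i$ for some $i$. A \emph{standard module} is a finite direct sum of modules $P(w)\otimes\St_\rho$, with $w$ gentle and valued in $[0,h+1-\rho]$.

\begin{lemma}\label{standard}
If $(D,F)$ is admissible, then some power of $D$ carries a filtration making it standard.
\end{lemma}
\begin{proof}
Isocrystals over $\Qb$ are semisimple, and $N$ lowers slopes by $1$. So $D$ is a sum of $(\varphi,N)$-modules $S\otimes\St_\rho$ with $S$ a simple isocrystal. The slopes of $D$ lie in $[0,h]$, so the slope of $S$ lies in $[0,h+1-\rho]$. Every rational number in this interval is the mean of a gentle sequence with values in it.
\end{proof}

\section{Families of filtrations}\label{connect}

\subsection{Overview}

Let $(P,F_P)=P(w)$, where $w$ repeats the block $(0,0,1,\dots,h,h-1,\dots,1)$. This module is standard and isoclinic, and every integer in $[0,h]$ is a jump of $F_P$. Let $D_1$ be a $(\varphi,N)$-module of rank $n$ with two admissible filtrations $F_1$ and $F_V$. Put
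\[ (D,F)=(P,F_P)^n\oplus(D_1,F_1). \]

\begin{thm}\label{chain}
There is a field $L_1$ with the following property. For all $L\supset L_1$ and $m\geq1$, any $\lambda\in\Z_p[\![\Gal_L]\!]$ which kills a neighborhood of $(D,F)^m$ kills a neighborhood of $(D_1,F_V)^m$.
\end{thm}

We first build the families with coefficients in $B$, where no Galois action has to be respected, and then approximate them by algebraic ones.

\subsection{Arcs}

Let $\mathfrak a$ be the Banach algebra $\End_B(\Xi_D/t^h\Xi_D)$, and let $Q=\Xi_D/\Lambda_F$. We call $g\in\mathfrak a\zz^\times$ an \emph{arc} if
\[ \pi_g:U_D\zz\to Q\zz,\qquad x\mapsto g^{-1}x \bmod\Lambda_F \]
is surjective. By \eqref{fund}, $1$ is an arc. Surjective operators between Banach spaces form an open set, so arcs do too. The values of an arc at $0$ and $1$ are constant arcs. Two constant arcs are \emph{linked} if they are joined by a finite chain of arcs, each traversed from $z=0$ to $z=1$. By linear interpolation, a constant arc is linked to every element of $\mathfrak a$ close to it.

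\begin{lemma}\label{continue}
Suppose that $F$ is defined over $L$ and that $g\in\End(D_L)[z]$ is an arc. If $\lambda$ kills a neighborhood of $(D,g(0)F)$, then it kills a neighborhood of $(D,g(1)F)$.
\end{lemma}
\begin{proof}
For $k\in\GL(D_L)$ close to $1$, the element $kg$ is an arc. Let $x\in V(D,kg(1)F)$. Then $\pi_{kg}(x)$ vanishes at $z=1$, so it equals $(z-1)\pi_{kg}(y)$ for some $y\in U_D\zz$. The series $\tilde x=x-(z-1)y$ satisfies $\tilde x(1)=x$, and $\tilde x(c)\in V(D,kg(c)F)$ for all $c\in\Z_p$. Hence $\lambda\tilde x\in U_D\zz$ vanishes at all small $c$. It is therefore zero, and $\lambda x=0$.
\end{proof}

\subsection{Split subquotients}

We say that a pair $(V,\Xi_V)$ is a \emph{split subquotient} of $(W,\Xi)$ if $V=W^2/W^1$ for subspaces $W^1\subset W^2\subset W$, and there are $B$-linear maps
\[ j:V_B\to W^2_B,\qquad r:W_B/W^1_B\to V_B \]
with the following properties: $j$ is a section of the projection, $r$ is a retraction of the inclusion, $j(\Xi_V)\subset\Xi$, and $r(\Xi)\subset\Xi_V$. Then $rj=1$, and $\Xi_V$ is the lattice induced by $\Xi$.

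\begin{lemma}\label{contract}
Let $(W,\Xi)$ be the pair of $(P,F_P)^n$, and let $(V,\Xi_V)$ be any pair of rank $n$. There are elements $k\in\GL(\Xi)$, arbitrarily close to $1$, such that $kW_B=W'_B$ for a form $(W',\Xi)$ having $(V,\Xi_V)$ as a split subquotient.
\end{lemma}
\begin{proof}
By elementary divisors, $\Xi_V$ is a $\GL_n(B)$-translate of $\Xi_0=\bigoplus t^{-k_i}Be_i$, where $(e_i)$ is a basis of $V$ and $0\leq k_1\leq\dots\leq k_n\leq h$. Lower triangular matrices preserve $\Xi_0$. By Gaussian elimination over the local ring $B$, we may reorder the basis so that $\Xi_V=u\Xi_0$ with $u$ upper triangular and unipotent. In particular, each $(\Q_p,t^{-k_i}B)$ is a split subquotient of $(V,\Xi_V)$: use the standard flag, with $j(1)=ue_i$ and $r=e_i^*u^{-1}$.

Apply this last remark to the pair of $P$, for which all exponents $0,\dots,h$ occur. It shows that $(V,\Xi_0)$ is a split subquotient of $(W,\Xi)$; let $j,r$ now denote the maps for this subquotient. Conjugating $u$ by $\mathrm{diag}(p^{-m},\dots,p^{-nm})$ gives matrices $u_m\to1$ with $(V,u_m\Xi_0)\cong(V,\Xi_V)$. Put $\gamma_m=1+j(u_m-1)r\in\GL(W_B)$. Since $\gamma_mj=ju_m$ and $r\gamma_m=u_mr$, the pair $(V,\Xi_V)$ is a split subquotient of $(W,\gamma_m\Xi)$.

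It remains to move $\gamma_m\Xi$ back to $\Xi$. Consider the maps of Banach spaces
\[ \alpha_\gamma:(\B_e\cap t^{-h}B)\otimes\End(W)\to t^{-h}\End(W_B)/\End(\Xi),\qquad\psi\mapsto\gamma^{-1}\psi. \]
As $P$ is isoclinic, the isocrystal $\End(P^n)$ is trivial. So there is a $\Q_p$-space $E$ with $\B_e\otimes\End(W)=\B_e\otimes E$ and $\End(\Xi)=E_B$. The fundamental exact sequence shows that $\alpha_1$ is surjective. Now $\alpha_{\gamma_m}\to\alpha_1$ and $\alpha_1(1)=0$, so there are elements $\psi_m\in\ker\alpha_{\gamma_m}$ tending to $1$.

For large $m$ we have $\gamma_m^{-1}\psi_m\in\GL(\Xi)$, and so $\det\psi_m\in\B_e\cap B^\times=\Q_p^\times$. Thus $\psi_m$ is an automorphism of $\B_e\otimes W$ carrying $\Xi$ to $\gamma_m\Xi$. Take $W'=\psi_m^{-1}W$ and $k=\psi_m^{-1}\gamma_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{chain}]
Let $V=V(D_1,F_V)$ and $V_1=V(D_1,F_1)$. Apply Lemma~\ref{contract} to $(V,\Xi_{D_1})$, with $k$ so close to $1$ that $g_0=k\oplus1$ is linked to $1$. Then $g_0\Lambda_F=(W'\oplus V_1)_B$. Let $W^1\subset W^2\subset W'$ and $j,r$ be the data of the split subquotient.

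\emph{Step 1: exchanging $V$ and $V_1$.} On $\Xi_D=\Xi\oplus\Xi_{D_1}$ put
\[ \varrho(z)=\begin{pmatrix}1&zj\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-zr&1\end{pmatrix}\begin{pmatrix}1&zj\\0&1\end{pmatrix},\quad\text{so that}\quad\varrho(1)=\begin{pmatrix}1-jr&j\\-r&0\end{pmatrix}. \]
We claim that $\varrho g_0$ is an arc. This means that $\varrho^{-1}$ induces a surjection $U_D\zz\to(\Xi_D/g_0\Lambda_F)\zz$. This map respects the filtrations induced by
\[ W^1\subset W^2\oplus V_1\subset W'\oplus V_1 . \]
On the first and last graded pieces $\varrho$ is the identity. The middle graded piece of $U_D$ is $U_{D_1}\oplus U_{D_1}$. There $\varrho$ acts by a matrix in $\mathrm{SL}_2(\Z[z])$, which is an automorphism of $(U_{D_1}\oplus U_{D_1})\zz$. So all three graded maps are surjective by \eqref{fund}, which proves the claim.

Hence $g_1=\varrho(1)g_0$ is linked to $1$. The formula for $\varrho(1)$ gives
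\[ g_1\Lambda_F=\Lambda'\oplus\Lambda_{F_V},\qquad\text{where }\Lambda'=(1-jr)W'_B\oplus j(V_{1,B}). \]

\emph{Step 2: making the endpoint algebraic.} By Colmez's theorem \cite{Col}, $\overline{\Q}_p$ is dense in $B$. Since $t^h\Xi\subset\Lambda'\subset\Xi$, we can write $\Lambda'=a\Lambda_{F''}$ with $a\in\GL(\Xi)$ and $F''$ a filtration on $P^n$. Choose an algebraic $a'$ close to $a$. Then $g_2=(a'a^{-1}\oplus1)g_1$ is linked to $1$, and $g_2\Lambda_F$ is the lattice of $F'\oplus F_V$, where $F'=a'F''$. This filtration has the same type as $F$, so it equals $bF$ for an algebraic automorphism $b$.

The element $c=g_2^{-1}b$ is a unit of the closed subalgebra $\mathfrak s\subset\mathfrak a$ preserving $\Lambda_F$. Reduction modulo $t$ gives a continuous surjection $\mathfrak s\to\prod_i\End(\gr_F^iD_{\C_p})$ with nilpotent kernel. After changing $b$ by an algebraic element preserving $F$, we may assume that the image of $c$ is close to $1$. Then $1+z(c-1)$ is a unit of $\mathfrak s\zz$, so $g_2(1+z(c-1))$ is an arc. Thus $b$ is linked to $1$.

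\emph{Step 3: making the chain algebraic.} Approximate the intermediate endpoints of the chain from $1$ to $b$ by algebraic elements. Then approximate each arc by an algebraic polynomial with the new endpoints. By openness we get a chain of arcs from $1$ to $b$ defined over some $L_1$. Lemma~\ref{continue} applies equally to their $m$-fold direct sums, over any $L\supset L_1$. Since $(D_1,F_V)$ is a summand of $(D,bF)$, the theorem follows.
\end{proof}

\section{Two families of hypersurfaces}\label{geometry}

\subsection{Overview}

Let $d\geq4$ be prime to $p$, let $\Delta=\mu_d^{h+2}$, and assume that $\mu_d\subset K$. Let $s$ range over forms of degree $d$ in $x_0,\dots,x_{h+1}$. For an integer vector $a$, write $|a|=\sum a_i$. When $*=\cris$ we use the family
\[ X_{q,s}:\quad\textstyle\sum x_i^d+s=0, \]
which does not depend on the auxiliary parameter $q$. When $*=\st$, we choose $\eps=(\eps_0,1,\dots,1)$ with $\eps_0\in\{0,1\}$ and $p\nmid|\eps|$. We take $d=M|\eps|$ and use
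\[ X_{q,s}:\quad\textstyle\sum x_i^d-q^{-M}x^{M\eps}+qs=0. \]
The group $\Delta$ acts on the subfamily $s=0$ by scaling the $x_i$; in the second case $\zeta\in\Delta$ also multiplies $q$ by $\zeta^\eps$.

We will see that the primitive de Rham cohomology has unipotent monodromy around $q=0$. Let $D$ be the fiber at the origin of its canonical extension, taken over $K_0$, and let $R$ be the residue. Near the origin, the canonical extension is identified with $D\otimes\mathcal O$, with connection $d+R\,dq/q$. The identification is defined over $\Q$, and it converges near the origin both $p$-adically and over $\C$. It turns the Hodge filtration into a varying filtration $F(q,s)$ of $D$. Put $F_0=F(0,0)$.

The action of $\Delta$ on $D$ preserves $R$, $F_0$ and the cup product. Write $D_a$, for $a\in(\Z/d)^{h+2}$, for its eigenspaces, and put $\rho_a=\dim D_a$. Let $G$ be the identity component of the isometry group of $D$.

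\begin{prop}\label{geom}
Both families have the following properties.
\begin{enumerate}
\item There is a Frobenius $\varphi$ on $D$, commuting with $\Delta$ and scaling the cup product by $p^h$, with $R\varphi=p\varphi R$. There is an integer $e\geq1$ such that, for small $\ell,s$ over $K$, large $v\in e\Z$ and $q=p^v\exp(\ell)$,
\[ (D,\ \varphi,\ N=vR,\ \exp(\ell R)F(q,s)) \]
is the filtered module of a subrepresentation of $H(X)[1/p]$, for a variety $X/K$ of type $*$.
\item Each non-zero $D_a$ has a basis $c,Rc,\dots,R^{\rho_a-1}c$ splitting $F_0$, in which $R^jc$ has degree $\eta_a-j$ for an integer $\eta_a$. Moreover $\eta_a+\eta_{-a}=h+\rho_a-1$.
\item The Zariski closure of the formal germ $(\ell,q,s)\mapsto\exp(\ell R)F(q,s)$ contains the orbit $G\cdot F_0$.
\end{enumerate}
\end{prop}

The sign of $N$ in (1) depends on conventions and will play no role.

By (1) and (2), the linear map $\varphi^{[K_0:\Q_p]}$ has distinct eigenvalues on $D_a$. So $D_a$ is a sum of eigenlines $D_{a,j}$, for $0\leq j<\rho_a$, with $RD_{a,j}=D_{a,j+1}$ and $\varphi D_{a,j}=D_{pa,j}$. Give $D_{a,j}$ degree $\eta_a-j$, and let $F^\circ$ be the filtration defined by this grading. For $v\in\Q_p$, let $D(v)$ denote $D\otimes_{K_0}\Qb$ with $N=vR$.

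\begin{prop}\label{contains}
The filtration $F^\circ$ is admissible on $D(0)$. Let $D_0$ be a standard module, with $N=0$ if $*=\cris$. For suitable $d$ there is a set $\Sigma$ of characters, with $p\Sigma=\Sigma$ and $\Sigma\cap-\Sigma=\emptyset$, such that $D_0$ is a summand of $(\bigoplus_{a\in\Sigma}D(v)_a,F^\circ)$ for every $v\neq0$.
\end{prop}

\subsection{Models and periods}

\begin{proof}[Proof of Proposition~\ref{geom}(1)]
For $*=\cris$ we have $R=0$. The assertion is the crystalline comparison theorem, combined with the following fact: the crystalline identification of the de Rham cohomologies of two fibers congruent modulo $p^2$ is parallel transport \cite{BO}.

Let $*=\st$. The orders in $q$ of the coefficients of the equation subdivide the Newton simplex by starring at $M\eps$. The monomials of $qs$ lie strictly above the resulting lower hull. The edges of each maximal simplex generate a lattice containing all differences of vertices of the Newton simplex, so this lattice has index prime to $p$. Hence all initial forms define smooth hypersurfaces in tori over $\Z_p$.

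After putting $q=u^e$ for a suitable $e$, the associated toric degeneration of $\mathbf P^{h+1}$ has a projective semi-stable toric subdivision (\cite{KKMS}; see \cite[\S2]{HeK}). The closure $\mathcal X$ of our hypersurface meets all strata transversally. So near the origin of the $(u,s)$-space over $\Z_p$, it is strictly semi-stable, with local equations $y_1\cdots y_r=u$. For $u\neq0$ the fiber $X_{q,s}$ is smooth, and $\mathcal X_{u,s}$ maps birationally onto it. For $0\neq u\in p\mathcal O_K$, the standard triangulation of a dilated simplex turns $\mathcal X_{u,s}$ into a semi-stable model. This is our variety $X$.

Let $\widetilde D$ be the logarithmic de Rham cohomology of the fiber at the origin. It is the log crystalline cohomology of the closed fiber, and so carries a Frobenius. The fiber at $(u,s)=(p^{v/e},0)$ is log smooth, vertical and of Cartier type, so the semi-stable comparison theorem applies to it \cite{Ni}. It is the fiber at $z=p$ of the log smooth family $u=z^{v/e}$ over $\Z_p[\![z]\!]$. By the constructions of \cite[\S\S3--5]{HK}, its Hyodo--Kato cohomology is $\widetilde D$, its monodromy operator is the residue $vR$, and its Hyodo--Kato isomorphism is the canonical trivialization at $z=p$.

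For small $\ell,s$, the fiber at $(p^{v/e}\exp(\ell/e),s)$ agrees with this one modulo $p^2$ as a log scheme. The crystalline identification is again parallel transport, and it gives the filtration $\exp(\ell R)F(q,s)$.

The summand $D\subset\widetilde D$ is cut out by an algebraic correspondence on a smooth fiber, so its projector commutes with $\varphi$. Finally, each element of $\Delta$ lifts over $W(\overline{\mathbf F}_p)$ to a toric automorphism of $\mathcal X|_{s=0}$ which multiplies $u$ by a Teichm\"uller unit. It therefore commutes with $\varphi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{geom}(3)]
The germ is defined over $\Q$, so we may work over $\C$. It is polynomial in $\ell$, so its closure contains the filtrations $\exp(R\log q)F(q,s)$. These are the values of the period map on an open subset of the space of all smooth hypersurfaces of degree $d$. By analytic continuation, the closure contains their monodromy orbits. The Zariski closure of the monodromy group contains $G$ \cite{Bea}. Since $R\in\operatorname{Lie}G$, the closure contains $G\cdot F(q,s)$, and we let $(q,s)\to0$.
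\end{proof}

\subsection{The eigenspaces}

Set $s=0$, and let $\Theta$ be the defining polynomial. For $b\in\Z_{>0}^{h+2}$ with $|b|=kd$, put
\[ \omega_b=(k-1)!\,\operatorname{Res}\frac{x^b\,\Omega}{x_0\cdots x_{h+1}\Theta^k}, \]
where $\Omega$ is the standard form on projective space. By Griffiths \cite{Gr}, $\omega_b$ lies in $F^{h+1-k}$. These classes generate the primitive cohomology, with relations given by integration by parts.

For $a\in(\Z/d)^{h+2}$, represented in $[0,d)^{h+2}$, put $k(a)=\lceil|a|/d\rceil$. For the Fermat hypersurface, the $\omega_b$ with all $b_i<d$ form a basis. This proves Proposition~\ref{geom}(2) for $*=\cris$. Indeed, $D_a\neq0$ exactly when all $a_i\neq0$ and $d$ divides $|a|$, and then $\rho_a=1$ and $\eta_a=k(-a)-1$.

\begin{lemma}\label{dwork}
Let $*=\st$. The monodromy is unipotent, and Proposition~\ref{geom}(2) holds. Suppose moreover that $a_0\neq0$, that exactly $\rho\geq1$ entries of $a$ vanish, and that $|a|$ is divisible by $|\eps|$ but not by $d$. Then $\rho_a=\rho$, and the lowest degree in $D_a$ is $k(-a)-1$.
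\end{lemma}
\begin{proof}
Let $\mathbf e_i$ be the standard basis vectors. The relations are
\[ b_i\omega_b=d\,\omega_{b+d\mathbf e_i}-\eps_iMq^{-M}\omega_{b+M\eps}, \]
where $b_i=0$ is allowed and the left side is then zero. With $\vartheta=q\,d/dq$, we obtain
\[ M\omega_{b+M\eps}=-q^M\vartheta\omega_b,\qquad d\,\omega_{b+d\mathbf e_i}=(b_i-\eps_i\vartheta)\omega_b. \]
Computing $\omega_{b+d\eps}$ in two ways gives a differential equation for $\omega_b$ whose exponents at $0$ are among the integers $b_i$. This proves unipotence. If $\eps_0=0$, the relations also give $\omega_b=0$ whenever $d\mid b_0$, so in that case we may ignore characters with $a_0=0$.

Expand $\omega_b=\sum_\beta c(b-\beta\eps,\beta)q^\beta$ in $D(\!(q)\!)$. The coefficient $c(a,\beta)$ lies in $D_a$, and these coefficients span $D$. They satisfy
\begin{equation}\label{rec}
\begin{aligned}
M\,c(a,\beta+M)&=-(\beta+R)\,c(a,\beta),\\
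d\,c(a+d\mathbf e_i,\beta)&=(a_i-\eps_iR)\,c(a,\beta).
\end{aligned}
\end{equation}

We claim that $c(a,\beta)=0$ if all $a_i>0$. For large $m$ we have $c(a+md\eps,\beta-md)=0$, because $\omega_{a+\beta\eps}$ has a pole of finite order. The first recursion gives $c(a+md\eps,\beta)=0$. By the second, this is the image of $c(a,\beta)$ under an invertible operator, which proves the claim. In particular, only coefficients with $\beta>0$ can be non-zero.

Now let $a\in[0,d)^{h+2}$ with $D_a\neq0$. Choose $\beta_0\in(0,M]$ such that $d$ divides $|a+\beta_0\eps|$, and put $c_a=c(a,\beta_0)$. The first recursion is invertible for $\beta>0$, and the second is invertible for $a_i\neq0$. So every coefficient in $D_a$ is a polynomial in $R$ applied to $c_a$. Hence $R$ has a single Jordan block on $D_a$.

By Schmid \cite{Sc}, $F_0$ and the monodromy filtration centered at $h$ form a mixed Hodge structure, in which $R$ has type $(-1,-1)$. On graded pieces, complex conjugation exchanges $a$ and $-a$. The top graded piece of $D_a$ therefore has a type $(\eta_a,\eta_{-a})$, of sum $h+\rho_a-1$. Lifting its generator to $F_0^{\eta_a}D_a$ proves Proposition~\ref{geom}(2).

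Suppose finally that $a$ is as in the last assertion, and define $\beta_0$ and $c_a$ in the same way. Then $\beta_0\not\equiv0\bmod M$. So \eqref{rec} has a solution in $K_0[R]/R^\rho$, supported on the indices congruent to $(a,\beta_0)$ modulo $(d,M)$, with value $1$ at $(a,\beta_0)$. It vanishes when all entries of the first index are positive, so it defines Laurent series. These satisfy the relations of the $\omega_b$. We obtain a horizontal map $D(\!(q)\!)\to(K_0[R]/R^\rho)(\!(q)\!)$. It is constant, because the residues are nilpotent, and it sends $c_a$ to $1$. Thus $\rho_a\geq\rho$. The claim gives $R^\rho c_a=0$, so $\rho_a=\rho$.

The claim also shows that $q^{-\beta_0}\omega_{a+\beta_0\eps}$ is regular at $q=0$, with value $c_a$. Hence $\eta_a\geq h+1-k(a)$, and similarly for $-a$. Since $k(a)+k(-a)=h+3-\rho$ and $\eta_a+\eta_{-a}=h+\rho-1$, both inequalities are equalities. So $\eta_a-(\rho-1)=k(-a)-1$.
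\end{proof}

\subsection{Finding the standard modules}

Write $\{\cdot\}$ for fractional part. An \emph{orbit} means an orbit under multiplication by $p$.

\begin{lemma}\label{digits}
Let $h'\geq0$, and let $w$ be gentle with values in $[0,h']$. There are infinitely many orbits of vectors $\alpha\in(\Z_{(p)}/\Z\smallsetminus\{0\})^{h'+2}$ such that $\sum_j\{p^i\alpha_j\}=w_i+1$ for all $i$, and such that the mean over $i$ of $\{p^i\alpha_0\}-\{p^i\alpha_{h'+1}\}$ is positive.
\end{lemma}
\begin{proof}
Put $k_i=w_i+1$. Gentleness gives $0\leq pk_i-k_{i+1}\leq(p-1)(h'+2)$. Write this number as the sum of a column of $h'+2$ base $p$ digits, filled greedily from the top. One period of $w$ gives a block of columns. A column with $k_i=k_{i+1}$ has top digit $p-1$ and bottom digit $0$.

For $m\geq1$, concatenate $m$ copies of the block with the $h'+2$ blocks obtained by cyclically permuting its rows, and repeat periodically. Let $\alpha_j$ have the $j$th row as its base $p$ expansion. Each row contains both $0$ and $p-1$, so $0<\alpha_j<1$. We have
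\[ \sum_j\{p^i\alpha_j\}=\sum_{l\geq0}(pk_{i+l}-k_{i+l+1})p^{-l-1}=k_i. \]
The mean in the statement is a fixed positive multiple of $m/(m+h'+2)$. It is an invariant of the orbit, so different values of $m$ give different orbits.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{contains}]
For an orbit $O$ of characters occurring in $D$, let $S_O=\bigoplus_{a\in O}\ker(R|D_a)$. The filtrations $F_0$ and $F^\circ$ agree on $S_O$. We claim that $t_H(S_O)=t_N(S_O)$. For $*=\cris$ this holds because $S_O$ is a summand of an admissible module.

For $*=\st$, let $\mathcal Y/\Z_p$ be the fiber of $\mathcal X$ at the origin. Its strata are smooth and projective. So its cohomology $H^h(\mathcal Y)$, computed from the simplicial scheme of strata, is a weakly admissible filtered $\varphi$-module. The specialization map from $H^h(\mathcal Y)$ to $\ker R$ commutes with $\varphi$. It is surjective by the local invariant cycle theorem \cite{Cl}, and it is strict for the filtrations because it is a morphism of mixed Hodge structures. So $S_O$ is a quotient of a weakly admissible module, and $t_H(S_O)\geq t_N(S_O)$. Now $(D(0),F^\circ)$ is a sum of Tate twists of the $S_O$, and $t_H(D)=t_N(D)$ by Proposition~\ref{geom}(1). The claim follows.

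Let $a\in O$, and let $w_i$ be the lowest degree in $D_{p^ia}$. By the claim and the triviality of unit-root isocrystals over $\Qb$, the module $S_O\otimes\Qb$ is a power of $P(w)$. This proves admissibility. It also shows that, for $v\neq0$, the $O$-part of $(D(v),F^\circ)$ is a power of $P(w)\otimes\St_{\rho_a}$.

For each summand $P(w)\otimes\St_\rho$ of $D_0$, choose $\alpha$ as in Lemma~\ref{digits} with $h'=h+1-\rho$, using distinct orbits for distinct summands. Take $d$ (resp.\ $M$) to be a large common denominator prime to $p$. Put
\[ a=-d\alpha\quad\text{if }*=\cris,\qquad a=-d(\alpha_0,\dots,\alpha_{h'},0,\dots,0)\quad\text{if }*=\st. \]
In both cases $k(-p^ia)-1=w_i$. By the description of the Fermat eigenspaces and Lemma~\ref{dwork}, the orbit of $a$ supplies the required summand. Let $\Sigma$ be the union of these orbits. Negation changes the sign of the mean in Lemma~\ref{digits}, so $\Sigma\cap-\Sigma=\emptyset$.
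\end{proof}

\section{Density of geometric representations}\label{density}

\subsection{Overview}

In this section $L=\breve K$. We prove the following.

\begin{thm}\label{osgood}
Every $\lambda\in I_K^*$ kills a neighborhood of every standard module $D_0$, where we require $N=0$ if $*=\cris$.
\end{thm}

Choose a family as in Proposition~\ref{contains}. Unramified extensions of $K$ do not change $I_K^*$, so we may assume that $\mu_d\subset K$. Let $\mathfrak n\subset\End(D_K)$ consist of the maps which strictly lower the degree, and let $\mathfrak u=\mathfrak n\cap\operatorname{Lie}G$. By Proposition~\ref{geom}(2), $F_0=(1+x^0)F^\circ$ for an element $x^0\in\mathfrak n$ commuting with $\Delta$. We can therefore write
\[ \exp(\ell R)F(q,s)=(1+\omega(\ell,q,s))F^\circ \]
with $\omega$ valued in $\mathfrak n$. The series $\omega$ is polynomial in $\ell$, and $\omega(\ell,0,0)$ commutes with $\Delta$.

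Let $\mathbf T$ be the $\Q_p$-torus with points $\Q_p[\Delta]^\times\times\Q_p^\times$. It acts on $D$, with $c$ in the second factor acting on $D_{a,j}$ by $c^{-j}$. This action preserves $\varphi$ and the grading. It scales $R$ by the character $\nu=c^{-1}$.

Comparing Frobenius eigenvalues, we see that $D_{a,j}$ pairs non-trivially only with $D_{-a,\rho_a-1-j}$. The degrees of these lines add up to $h$. Hence $\operatorname{Lie}G$ is graded, and $\exp(\mathfrak u)F^\circ$ is open in $G\cdot F^\circ$. Moreover, the cocharacter $\kappa$ of $\mathbf T$ acting on $D_{a,j}$ by $c^{2j+1-\rho_a}$ takes values in $G$, and $\kappa(c)x^0\kappa(c)^{-1}\to0$ as $c\to0$. The orbit $G\cdot F_0$ is closed, so it contains $F^\circ$, and $y^0=\log(1+x^0)$ lies in $\mathfrak u$.

\subsection{The power series attached to $\lambda$}

For $v\in\Q_p$ and $x\in\mathfrak n_L$, put $V(v,x)=V(D(v),(1+x)F^\circ)$. Write $U=U_{D(0)}$, $\Xi=\Xi_{D(0)}$ and $Q=\Xi/\Lambda_{F^\circ}$. For $\xi=\pm\log([p^\flat]/p)\in B$ we have $U_{D(v)}=\exp(v\xi R)U$.

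Define $\pi_g:U\to Q$ as in Section~\ref{connect}. The map $\pi_1$ is surjective, because $F^\circ$ is admissible. The torus $\mathbf T$ acts on $U$ and $Q$ through a finite product of fields in $\End(D)^{\varphi=1}$, so $\pi_1$ has a continuous $\mathbf T$-equivariant section $\sigma$. For small $(v,x)$, put $g=\exp(-v\xi R)(1+x)$ and
\[ \Psi(v,x)=\exp(v\xi R)\bigl(1+\sigma(\pi_g-\pi_1)\bigr)^{-1}\big|_{V(0,0)}. \]
Since $\pi_1(1+\sigma(\pi_g-\pi_1))=\pi_g$, this is an isomorphism from $V(0,0)$ onto $V(v,x)$. Put $f=\lambda\circ\Psi$. This is a convergent sum of continuous homogeneous $\Q_p$-polynomial maps, with values in the Banach space $\Hom(V(0,0),\Xi/t^{h+1}\Xi)$. We have $f(v,x)=0$ if and only if $\lambda$ kills $V(v,x)$. The construction gives
\begin{equation}\label{equiv}
f(\nu(\theta)v,\theta x\theta^{-1})=\theta f(v,x)\theta^{-1}\qquad(\theta\in\mathbf T).
\end{equation}
Using $\theta=\kappa(c)$, we may enlarge the domain on which these statements hold to a lattice containing $(0,x^0)$. Similarly, $f(v,\exp(y)-1)$ converges on a lattice in $\Q_p\times\mathfrak u_L$ containing $(0,y^0)$.

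Restrict $f$ to $\Q_p\times\mathfrak n$, and extend scalars to a Galois closure $E$ of $K$. We have $\mathfrak n\otimes_{\Q_p}E=\bigoplus_{\tau:K\to E}\mathfrak n_\tau$. So $f$ becomes a power series in $v$ and in the entries of matrices $x_\tau$, taken with respect to the lines $D_{a,j}$. Call an entry \emph{outer} if it joins lines with different characters $a$.

\begin{lemma}\label{poly}
Fix $\tau$. Suppose that a monomial occurring in $f$ has degree $m$ in the outer entries of the $x_{\tau'}$ with $\tau'\neq\tau$. Then its total degree in all the remaining variables is at most $h(m+1)$.
\end{lemma}
\begin{proof}
Let $e_a\in K[\Delta]$ be the idempotents, and put $\eta_a=0$ if $D_a=0$. The grading of $D_K$ is given by the cocharacter $c\mapsto(\sum_ac^{\eta_a}e_a,c)$ of $\mathbf T_K$. Let $\mu_\tau$ be its base change along $\tau$. Its image in $\End(D)^{\varphi=1}\otimes E$ has the form $\sum_{i=0}^hc^i\varpi_i$, with orthogonal idempotents $\varpi_i$. So it has weights in $[-h,h]$ on each $\mathfrak n_{\tau'}$ and on the target of $f$.

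Its weights on $\mathfrak n_\tau$ are negative, by the definition of $\mathfrak n$. Its weights on $v$ and on all non-outer entries are also negative, since the first factor of $\mathbf T$ acts trivially on them. Thus a monomial of degree $m'$ in the remaining variables has weight at most $hm-m'$. The identity \eqref{equiv} holds over $E$ by Zariski density of $\mathbf T(\Q_p)$. So the coefficient of this monomial vanishes unless $hm-m'\geq-h$.
\end{proof}

\subsection{Proof of Theorem~\ref{osgood}}

\emph{Step 1: the series $\phi(v,\ell,q,s)=f(v,\omega(\ell,q,s))$ vanishes identically.} By Proposition~\ref{geom}(1), it vanishes when $v$ is a large, sufficiently divisible integer and $q=p^v\exp(\ell)$. Suppose that $\phi\neq0$, and let $\phi_k$ be its first non-zero homogeneous part in $q$. Divide by $p^{kv}$, and let $v$ tend to infinity while converging $p$-adically to a given small $v_0$. This gives
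\[ \phi_k(v_0,\ell,\exp(\ell),s)=0 \]
for all small $v_0,\ell,s$.

The outer entries of $\omega$ vanish at $q=s=0$. By Lemma~\ref{poly}, only finitely many monomials of $f$ contribute to a given Taylor coefficient of $\phi$ in $(v,q,s)$. That coefficient is therefore a polynomial in the variables $\ell_\tau=\tau(\ell)$. Distinct monomials in the $\exp(\ell_\tau)$ are linearly independent over such polynomials. So $\phi_k=0$, a contradiction.

\emph{Step 2: removing transversality.} The conjugates under the various $\tau$ of a variable in $K$ are independent linear coordinates on $K\otimes_{\Q_p}E$. Step 1 therefore says that
\[ f\bigl(v,(\omega_\tau(\ell_\tau,q_\tau,s_\tau))_\tau\bigr)=0 \]
as a formal series, with a separate set of variables for each $\tau$.

Expand $f$ around $(0,x^0)$. Since $x^0$ has no outer entries, Lemma~\ref{poly} shows the following: for each $\tau$, every Taylor coefficient with respect to $v$ and the $x_{\tau'}-x^0_{\tau'}$, $\tau'\neq\tau$, is a \emph{polynomial} in $x_\tau$. This remains true after substituting, for each such $x_{\tau'}$, any formal series with constant term $x^0_{\tau'}$.

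By Proposition~\ref{geom}(3), a polynomial which vanishes on the germ $\omega_\tau$ vanishes on $\exp(\mathfrak u_\tau)-1$. So the displayed identity survives when we replace $\omega_\tau$ by $\exp(y^0_\tau+y_\tau)-1$, with $y_\tau$ a formal variable in $\mathfrak u_\tau$. Do this for one $\tau$ after another. We find that $f(v,\exp(y)-1)$ vanishes near $(0,y^0)$ in $\Q_p\times\mathfrak u$. It converges on a lattice containing this point, so all its homogeneous parts vanish on $\Q_p\times\mathfrak u$.

\emph{Step 3: conclusion.} The same argument applies over every finite unramified extension of $K$. The union of these is dense in $L$, so the homogeneous parts vanish on $\Q_p\times\mathfrak u_L$. Thus $\lambda$ kills $V(D(v),\exp(y)F^\circ)$ for all small $v$ and all small $y\in\mathfrak u_L$.

Fix a small $v\neq0$, and let $D_\Sigma=\bigoplus_{a\in\Sigma}D(v)_a$. Every filtration on $D_{\Sigma,L}$ near $F^\circ$ is $\exp(y)F^\circ$ for a small degree-lowering endomorphism $y$ of $D_{\Sigma,L}$. Its adjoint $y^*$ acts on $D_{-\Sigma,L}$, and $y-y^*$ lies in $\mathfrak u_L$. As $\Sigma\cap-\Sigma=\emptyset$, the module $(D_\Sigma,\exp(y)F^\circ)$ is a summand of $(D(v),\exp(y-y^*)F^\circ)$. So $\lambda$ kills a neighborhood of $(D_\Sigma,F^\circ)$, and hence of its summand $D_0$. \qed

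\section{Admissible loci}\label{proofs}

\subsection{A single representation}

\begin{prop}\label{uniform}
Let $V$ be a semi-stable (resp.\ crystalline) representation of $\Gal_K$ with weights in $[0,h]$, and let $(D_V,F_V)$ be the filtered module of $V|_{\Gal_{\breve K}}$. For every sufficiently large finite extension $K'/K$ and every $m\geq1$, each element of $I_{K'}^{\st}$ (resp.\ $I_{K'}^{\cris}$) kills a neighborhood of $(D_V,F_V)^m$.
\end{prop}
\begin{proof}
We may replace $V$ by a power. By Lemma~\ref{standard}, we may then choose a filtration $F_1$ making $D_V$ standard. All powers of $(P,F_P)^{\dim V}\oplus(D_V,F_1)$ are standard. Apply Theorem~\ref{osgood} over $K'$, and then Theorem~\ref{chain}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We have already noted that (2) implies (1). Assume (1). De Rham representations are potentially semi-stable \cite{Ber}. By Proposition~\ref{uniform} and Lemma~\ref{inertia}, there is a finite Galois extension $K'/K$ such that $J_{K'}^*$ kills $T$. By Lemma~\ref{ann}, each $T/p^n$ is a $\Gal_{K'}$-subquotient of $H(X)$ for some $X/K'$ of type $*$. Let $X_n$ be $X$ viewed over $K$. Then $H(X_n)$ is the induction of $H(X)$, so it has $T/p^n$ as a $\Gal_K$-subquotient. Finally, $X_n\otimes_KK'$ is a disjoint union of conjugates of $X$, so it has type $*$.
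\end{proof}

\subsection{Families}

\begin{proof}[Proof of Theorem~\ref{loci}]
By \cite[\S5.3]{Bel}, the family over $A_{\dR}^{[0,h]}$ becomes semi-stable over a finite extension, by which we replace $K$. The semi-stable and crystalline loci with weights in $[0,h]$ are then unchanged by further extensions; denote their rings by $A_*$. In particular, $A_{\st}=A_{\dR}^{[0,h]}$.

Suppose that $A\to A'$ is a map to a finite $\Q_p$-algebra and that $J_{K'}^*$ kills $V\otimes_AA'$. By Lemma~\ref{ann} and Liu's theorem, the map factors through $A_*$. Ideals of $A$ are determined by such points. So it remains to show that $J_{K'}^*$ kills $V\otimes_AA_*$ for large $K'$.

The ring $A_*$ embeds in the product of its completions at finitely many maximal ideals. Over each completion, the family is pulled back from the generic fiber $S$ of one of Kisin's framed semi-stable (resp.\ crystalline) deformation rings with weights in $[0,h]$ \cite{Ki2}. It therefore suffices to treat the universal representation $V_S$.

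The ring $S$ is Noetherian and Jacobson, and it is reduced \cite{BG}. It carries a finite projective $(\varphi,N)$-module computing $\mathbf D_{\st}$ at Artinian points \cite{Ki2}. On each irreducible component, choose a maximal ideal $\mathfrak m$ at which the cokernels of all the $N^i$ are locally free. Then $S$ embeds in the product of its completions at these ideals. So it is enough to find, for each chosen $\mathfrak m$, a field $K'$ such that $J_{K'}^*$ kills $V_S/\mathfrak m^k$ for all $k$, and likewise for all larger fields.

Let $(D_1,F_1)$ be the filtered module over $\Qb$ of $V_S/\mathfrak m$, viewed as a $\Q_p$-representation. The filtered module of $V_S/\mathfrak m^k$ is a successive extension of, say, $m$ copies of $(D_1,F_1)$. By the choice of $\mathfrak m$, the rank of each $N^i$ is additive in these extensions. The same then holds on each slope part. These ranks determine a $(\varphi,N)$-module, by the decomposition used in Lemma~\ref{standard}. So each middle term is isomorphic to the sum of its end terms, and counting dimensions of $\Hom$ spaces shows that the extensions of $(\varphi,N)$-modules split.

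The filtered module is therefore $(D_1^m,uF_1^m)$, with $u$ block triangular and unipotent. Conjugating by scalars in $\Q_p^\times$ on the blocks, we can make $u$ as close to $1$ as we like without changing the isomorphism class. Proposition~\ref{uniform}, in which the field is independent of $m$, and Lemma~\ref{inertia} complete the proof.
\end{proof}

\end{document}
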